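\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\cS{{\mathcal S}}
\def\cN{{\mathcal N}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\eps{\varepsilon}
\def\ii{\sqrt{-1}\,}
\def\ddb{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\RCD}{RCD}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}

\title{The continuity method through its singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The Analytic Minimal Model Program aims to produce the contractions, flips and fibrations of birational geometry as limits of canonical families of K\"ahler metrics. La Nave and Tian \cite{LT} proposed to run it with an elliptic equation in place of the K\"ahler-Ricci flow, and they conjectured how the solutions behave at the singular time. In this paper we prove their conjecture on every compact K\"ahler manifold. We then show that the metrics pass continuously through all the later birational surgeries.

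Let $(M,\omega_0)$ be a compact K\"ahler manifold of dimension $n$. The equation of \cite{LT} (see also \cite{Ru}) is
\begin{equation}\label{eq:main}
\omega_t=\omega_0-t\Ric(\omega_t).
\end{equation}
We normalize $c_1(M)=-K_M=[\Ric(\omega_0)]$ and write $d_t$ for the distance of $\omega_t$. By \cite[Theorem 1.1]{LT}, the solution exists up to
$$T=\sup\{\,t\mid [\omega_0]-t\,c_1(M)\text{ is K\"ahler}\,\}.$$
If $T<\infty$ and the volume does not tend to zero, \cite[Theorem 1.2]{LT} gives convergence to a smooth metric outside a subvariety. Conjecture 4.1 of \cite{LT} makes no assumption on the volume. It predicts Gromov-Hausdorff convergence to a K\"ahler variety which is the base of a fibration of $M$, and convergence in a stronger topology, possibly the smooth one, over a Zariski open part of the base.

By a \emph{fibration} we mean a surjective holomorphic map with connected fibres between normal compact K\"ahler spaces; it may be bimeromorphic. If $T<\infty$, the base-point-free theorem of Hacon and Xie \cite[Theorem 1.4]{HX} gives a fibration $f:M\to Y$ such that $[\omega_0]-Tc_1(M)$ is the pull-back of a K\"ahler class. For rational classes this is the classical base-point-free theorem. Put $m=\dim Y$ and $M_y=f^{-1}(y)$. Let $\cS$ consist of the singular points of $Y$ and the critical values of $f$, and put $Y^\circ=Y\setminus\cS$.

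\begin{theo}\label{th:1}
Assume that $T<\infty$. There is a K\"ahler current $\omega_T$ on $Y$, with bounded potentials and smooth on $Y^\circ$, such that the following hold.

\smallskip\noindent
(1) The identity of $Y^\circ$ extends to a homeomorphism from the metric completion of $(Y^\circ,\omega_T)$ onto $Y$. The resulting metric space $(Y,d_T)$ is a non-collapsed $\RCD(-1/T,2m)$ space (a point if $m=0$).

\smallskip\noindent
(2) As $t\to T$, $d_t(x,x')\to d_T(f(x),f(x'))$ uniformly on $M\times M$. In particular, $(M,\omega_t)\to(Y,d_T)$ in the Gromov-Hausdorff topology.

\smallskip\noindent
(3) $\omega_t\to f^*\omega_T$ in $C^\infty_{\rm loc}(f^{-1}(Y^\circ))$. For $y\in Y^\circ$, the metrics $(T-t)^{-1}\omega_t|_{M_y}$ converge smoothly to the K\"ahler metric in $c_1(M_y)$ with Ricci form $T^{-1}\omega_0|_{M_y}$.
\end{theo}

This proves \cite[Conjecture 4.1]{LT}, with the smooth topology in its last part. For projective $M$, a rational class and $m=n$, the conjecture is a theorem of La Nave, Tian and Zhang \cite{LTZ}. In the rational collapsing case, Y. Zhang and Z. Zhang \cite{ZZ} proved weak convergence, and Gromov-Hausdorff convergence when $\cS=\emptyset$. Y. Zhang \cite{Zh} treated one-dimensional bases. Diameter bounds are in \cite{FGS,GPSS}. At infinite time, on a projective manifold with $K_M$ semi-ample, the analogues of (1) and (2) are due to Song-Tian-Zhang \cite{STZ} and Sz\'ekelyhidi \cite{Sz}. For the K\"ahler-Ricci flow at its first singular time, Jian and Song \cite{JS} recently proved convergence to a space homeomorphic to $Y$, and Li and Zhang \cite{LZ} identified it with the metric completion when $m=n$. Jian and Song also bound the diameters of all fibres by $C(T-t)^{1/2}$. That bound is false for \eqref{eq:main}; see Proposition \ref{prop:example}.

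The program of \cite[Section 4]{LT} asks for a continuation beyond $T$ on singular models of $M$. Put
$$\tau=\sup\{\,t\mid [\omega_0]-t\,c_1(M)\text{ is big}\,\}\in[T,\infty].$$

\begin{theo}\label{th:2}
There are a K\"ahler modification $W\to M$ and, for every finite $t\in(0,\tau]$, a fibration $f_t:W\to Y_t$ and a K\"ahler current $\omega_t$ on $Y_t$ with bounded potentials, with the following properties.

\smallskip\noindent
(1) For $t<T$, $(Y_t,\omega_t)$ is the smooth solution on $M$. For $t<\tau$, $f_t$ is bimeromorphic and $\omega_t$ solves \eqref{eq:main} on a Zariski open subset of $M$. The space $Y_t$ is the canonical model of $[\omega_0]+tK_M$ given by the minimal model program with scaling. It changes at finitely many times. If $\tau<\infty$, then $\dim Y_\tau<n$.

\smallskip\noindent
(2) Each $\omega_t$ is smooth on a Zariski open set, whose metric completion $(Y_t,d_t)$ is homeomorphic to $Y_t$ and is a non-collapsed $\RCD(-1/t,2\dim Y_t)$ space.

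\smallskip\noindent
(3) The map $t\mapsto f_t^*d_t\in C^0(W\times W)$ is continuous. Thus $(Y_t,d_t)$ is Gromov-Hausdorff continuous across every flip and divisorial contraction, and at the collapsing time $\tau$.

\smallskip\noindent
(4) If $\tau=\infty$ and the canonical class of the last model is semi-ample, then $(Y_t,t^{-1}\omega_t)$ converges in the same sense, as $t\to\infty$, to the completion of the generalized K\"ahler-Einstein metric of \cite{ST}. This completion is homeomorphic to the canonical model of $M$.
\end{theo}

Theorem \ref{th:2} uses the K\"ahler minimal model program of \cite{HX,HW} and the RCD theorem of Guo, Song and Sturm \cite{GSS}. We state these recent results in Section 5. Theorem \ref{th:1} uses \cite{HX} only for the existence of $f$.

In Section 2 we show that an RCD completion of a K\"ahler current with bounded potentials is homeomorphic to the underlying space. In Section 3 we prove a convergence theorem which allows collapsing and a singular total space. In Section 4 we obtain smooth convergence and finish the proof of Theorem \ref{th:1}. Section 5 contains the proof of Theorem \ref{th:2} and the problems that remain.

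\section{Metric completions}

The Riemannian metric of a K\"ahler form $\omega$ is $g=\omega(\cdot,J\cdot)$. Its Laplacian is $\Delta=2\Box$, where $\Box=\tr_\omega\ddb$. We put $d^c=\ii(\bar\partial-\partial)$, so that $dd^c=2\ddb$, $|d^cu|=|du|$ and $d^*d^cu=0$.

We use the following standard facts on $\RCD(K,N)$ spaces, $N<\infty$. Among compact spaces with quadratic energy, they are characterized by the weak Bochner inequality and the Sobolev-to-Lipschitz property \cite{EKS}. They satisfy the Bishop-Gromov, Poincar\'e and local Sobolev inequalities, and hence Moser's mean value inequality. They have Laplacian comparison \cite{Gi}, Gaussian heat kernel bounds \cite{JLZ}, and cutoff functions with bounded gradient and Laplacian \cite{MN}. The weak gradient of a Lipschitz function equals its slope almost everywhere \cite{Ch}. Spaces of unit mass and bounded diameter form a compact class in the measured Gromov-Hausdorff topology, and the energy is lower semicontinuous under this convergence \cite{GMS}.

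Let $Y$ be a normal compact space of dimension $m\ge1$ with a K\"ahler form $\omega_Y$. Let $\cS$ be a proper analytic subset containing the singular points, and put $Y^\circ=Y\setminus\cS$. We consider smooth K\"ahler metrics on $Y^\circ$ of the form
\begin{equation}\label{eq:class}
\omega=\omega_Y+\ddb\psi,\qquad \psi\in L^\infty,\qquad \omega\ge c\,\omega_Y\ \text{ for some }c>0.
\end{equation}
Let $Z$ be the metric completion of $(Y^\circ,\omega)$. Let $\mu$ be the volume measure, which is finite, extended by zero to $Z$. The identity of $Y^\circ$ extends to a continuous map $\pi:Z\to Y$.

We call $\omega$ \emph{admissible} if $\Ric(\omega)\ge-\omega$ on $Y^\circ$, $Z$ is a non-collapsed $\RCD(-1,2m)$ space, and $\pi$ is a homeomorphism. We then write $d_\omega$ for the distance on $Y$. It does not change if $\cS$ is enlarged.

\begin{prop}\label{prop:adm}
Let $\omega$ satisfy \eqref{eq:class} and $\Ric(\omega)\ge-\omega$. If $(Z,\mu)$ is a compact $\RCD(K,N')$ space for some $K$ and $N'<\infty$, then $\omega$ is admissible.
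\end{prop}

We separate points by peak functions, following Tian and Donaldson-Sun \cite{DS}. Sz\'ekelyhidi \cite{Sz} did this for RCD completions of projective varieties, and local versions appear in \cite{GSS,FS}. Those arguments use the holomorphic charts of \cite{LS} and cut off the singular sets of tangent cones. We use a weighted Bochner inequality instead (Lemma \ref{lem:gauge}), and assume nothing on $K_Y$.

Glue the functions $\log\sum|g_a|^2$, where the $g_a$ are local generators of the ideal of $\cS$, and multiply by a small constant (cf. \cite[Lemma 2.1]{DP}). This gives a smooth function $\sigma\le0$ on $Y^\circ$ with
\begin{equation}\label{eq:barrier}
\ddb\sigma\ge-\omega_Y,\qquad \sigma\to-\infty\ \text{ along }\cS.
\end{equation}
The functions $\eta_j=(1+\sigma/j)_+$ have compact support in $Y^\circ$ and increase to $1$. Since $\Delta\sigma\ge-C$,
\begin{equation}\label{eq:cutoff}
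\int|\nabla\eta_j|^2d\mu=-j^{-1}\int\eta_j\,\Delta\sigma\,d\mu\le C/j.
\end{equation}
So far we have used only \eqref{eq:class}. For the rest of this section we assume the hypotheses of Proposition \ref{prop:adm} and put $N=2m$.

\begin{lemm}\label{lem:removal}
Let $v$ be locally bounded on an open set $O\subset Z$ and smooth on $O\cap Y^\circ$. Suppose that $\Delta v\ge G$ on $O\cap Y^\circ$, where $G$ is locally bounded below on $O$. Then $v\in W^{1,2}_{\rm loc}(O)$ and $\Delta v\ge G$ weakly on $O$.
\end{lemm}
\begin{proof}
Let $\zeta\ge0$ be Lipschitz with compact support in $O$. We may assume that $v\ge0$ on its support. Testing with $\zeta^2\eta_j^2v$ bounds $\int\zeta^2\eta_j^2|\nabla v|^2$ independently of $j$, so $v\in W^{1,2}_{\rm loc}$. Now test with $\zeta\eta_j$, and use \eqref{eq:cutoff} and Fatou's lemma.
\end{proof}

\begin{lemm}\label{lem:rcd}
$Z$ is a non-collapsed $\RCD(-1,N)$ space. For $x\in Z$ and $s\le1$ we have $C^{-1}s^N\le\mu(B_s(x))\le Cs^N$, and $s^{-N}\mu(B_s(x))$ converges as $s\to0$.
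\end{lemm}
\begin{proof}
We follow Honda \cite{Ho}. Let $u$ be a finite sum of eigenfunctions of $Z$. Then $u$ and $\Delta u$ are Lipschitz, and are smooth on $Y^\circ$. By Lemma \ref{lem:removal}, the inequality
$$\tfrac12\Delta|\nabla u|^2\ge N^{-1}(\Delta u)^2+\langle\nabla u,\nabla\Delta u\rangle-|\nabla u|^2$$
holds weakly on $Z$. By spectral approximation it holds whenever $\Delta u\in W^{1,2}$. So $Z$ is $\RCD(-1,N)$. The volume statements follow from Bishop-Gromov; for the upper bound, apply it first at the points of the dense set $Y^\circ$. The lower bound shows that the $\mu$-null set $Z\setminus Y^\circ$ is ${\mathcal H}^N$-null. Hence $\mu={\mathcal H}^N$.
\end{proof}

For $r\le1$, let $Z_r$ be $Z$ with the metric $\omega_r=r^{-2}\omega$ and its volume measure. In the rest of this section, balls, norms and operators refer to $Z_r$, and constants are independent of $r$.

\begin{lemm}\label{lem:grad}
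If $u\in W^{1,2}(B_2(z))$ satisfies $|\Delta u|\le\Lambda|\nabla u|+a$ for constants $\Lambda$ and $a$, then
$$\sup_{B_1(z)}|\nabla u|\le C_\Lambda\big(\|\nabla u\|_{L^2(B_2(z))}+a\big).$$
\end{lemm}
\begin{proof}
Subtract the mean value of $u$. Let $\zeta$ be a cutoff with bounded gradient and Laplacian, and let $P_t$ be the heat semigroup. Then $\zeta u=\int_0^\infty e^{-t}P_tG\,dt$, where $G=(1-\Delta)(\zeta u)$ satisfies $|G|\le C_\Lambda(|u|+|\nabla u|+a)$. The Bochner inequality gives the Bakry-Ledoux estimate
$$|P_tG|^2+|\nabla P_tG|^2\le C(1+t^{-1})P_t(G^2),$$
and the heat kernel is at most $C(1+t^{-m})$. Hence $\|\zeta u\|_{W^{1,p'}}\le C\|G\|_{L^p}$ if $2\le p\le p'\le\infty$ and $1/p-1/p'<1/N$. Finitely many such steps, on shrinking balls, lead from $p=2$ to $p'=\infty$.
\end{proof}

Fix $x\in Z$. Let $\rho$ be the distance from $x$ in $Z_r$, and put $B_s=\{\rho<s\}$. The next lemma is the estimate of Cheeger and Colding \cite{CC}.

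\begin{lemm}\label{lem:cone}
Fix $L\ge2$. For small $r$ there is a function $b$ on $B_{2L}$ with $\Delta b=N$ and $|\nabla b|\le C_L$ such that, as $r\to0$,
$$\|b-\rho^2/2\|_{L^\infty}+\|\nabla(b-\rho^2/2)\|_{L^2}+\|\Hess b-g\|_{L^2}\to0.$$
\end{lemm}
\begin{proof}
By Laplacian comparison, $\nu=(N+\delta_r)\mu-\Delta(\rho^2/2)$ is a non-negative measure on $B_{7L}$, for suitable constants $\delta_r\to0$. For $\zeta=\frac12((6L)^2-\rho^2)_+$ we have
$$\int\zeta\,d\nu=(N+\delta_r)\int\zeta\,d\mu-\int_{B_{6L}}\rho^2d\mu.$$
This tends to zero, because $\mu(B_s)$ converges to a constant multiple of $s^N$. So $\nu(B_{5L})\to0$.

Solve $\Delta b=N$ with $v=b-\rho^2/2\in W_0^{1,2}(B_{5L})$. Moser iteration gives $|v|\le C_L$. Since $\Delta v=\nu-\delta_r\mu$, we get $\int|\nabla v|^2\to0$, and hence $\int v^2\to0$. By Lemma \ref{lem:grad}, $|\nabla b|\le C_L$ on $B_{4L}$. Thus on $B_{3L}$ we have $v\to0$ uniformly and $|\nabla b|^2-2b\to0$ in $L^1$. On $Y^\circ\cap B_{3L}$, Bochner's formula gives
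$$\tfrac12\Delta(|\nabla b|^2-2b)\ge|\Hess b-g|^2-C_Lr^2.$$
By Lemma \ref{lem:removal} we may integrate this against a cutoff with bounded Laplacian. This gives the Hessian estimate.
\end{proof}

Choose a connected Stein neighborhood $U$ of $y=\pi(x)$ on which $\omega=\ddb h$ with $h$ bounded. Since $\Delta h=N$, Lemmas \ref{lem:removal} and \ref{lem:grad} show that $h$ extends to a locally Lipschitz function on $\pi^{-1}(U)$. Put $h_r=r^{-2}h$. We now find an approximate harmonic conjugate of $h_r-b$.

\begin{lemm}\label{lem:gauge}
Given $R\ge1$ and $\delta>0$, for all small $r$ there are locally Lipschitz functions $b$ and $\theta$ on $B_R$ with
$$|b-\rho^2/2|\le\delta,\qquad \|d^c(h_r-b)-d\theta\|_{L^2(B_R)}\le\delta.$$
\end{lemm}
\begin{proof}
For small $r$, put $e(r)=\inf_\theta\|d^ch_r-d\theta\|_{L^2(B_1)}$. Taking $\theta=0$ gives $e(r)\le C/r$. Fix $L\ge R+1$, put $E=1+e(4Lr)$, and take $b$ from Lemma \ref{lem:cone}. Below, $o(1)$ refers to $r\to0$ with $L$ fixed, and $C$, $C_R$ do not depend on $L$.

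Let $\theta_0$ minimize the $L^2(B_{4L})$-norm of $A=d^ch_r-d\theta_0$. By scaling, the minimum is $(4L)^{m+1}e(4Lr)$. The bounded form $d^ch_r$ is weakly coclosed, by \eqref{eq:cutoff}. So $\theta_0$ is harmonic, and $A$ is locally bounded by Lemma \ref{lem:grad}. On $Y^\circ$ we have $d^*A=0$ and $dA=2\omega_r$. Thus $A$ is annihilated by the Hodge Laplacian, and $\Delta|A|^2\ge-2r^2|A|^2$. Lemma \ref{lem:removal} and the mean value inequality give $|A|\le C_LE$ on $B_{2L}$. Therefore $\alpha=A-d^cb$ satisfies
$$\|\alpha\|_{L^\infty(B_{2L})}\le C_LE,\qquad \|\alpha\|_{L^2(B_{2L})}\le CL^{m+1}E.$$

Next put $d\mu_b=e^{-b}d\mu$, and let $\theta_1$ minimize the $L^2(B_{2L},\mu_b)$-norm of $\beta=\alpha-d\theta_1$. Then $d_b^*\beta:=d^*\beta+\langle db,\beta\rangle=0$. As $\alpha$ is weakly coclosed, $|\Delta\theta_1|\le C_L(|\nabla\theta_1|+E)$. So $\beta$ is smooth on $Y^\circ$, and by Lemma \ref{lem:grad} and minimality,
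\begin{equation}\label{eq:beta}
\|\beta\|_{L^\infty(B_L)}\le C_LE,\qquad \int_{B_{2L}}|\beta|^2d\mu_b\le CL^{N+2}E^2.
\end{equation}
Moreover $d\beta=2(\omega_r-\ddb b)$ tends to zero in $L^2$.

Every compactly supported Lipschitz $1$-form $\gamma$ on $Y^\circ\cap B_{2L}$ satisfies the weighted Bochner identity
$$\int\big(|d\gamma|^2+|d_b^*\gamma|^2\big)d\mu_b=\int\big(|\nabla\gamma|^2+(\Ric+\Hess b)(\gamma,\gamma)\big)d\mu_b.$$
Take $\gamma=\eta_j\zeta\beta$ with $\zeta=(e^{-\rho/4}-e^{-L/4})_+$, and let $j\to\infty$. The terms containing $\nabla\eta_j$ disappear, since $\beta$ is bounded. We get
$$\int\zeta^2|\beta|^2d\mu_b\le3\int|\nabla\zeta|^2|\beta|^2d\mu_b+\int\zeta^2\Big(2|d\beta|^2+(r^2+|\Hess b-g|)|\beta|^2\Big)d\mu_b.$$
By \eqref{eq:beta} and Lemma \ref{lem:cone}, the last integral is $o(1)E^2$. Also $3|\nabla\zeta|^2\le\frac38(\zeta^2+e^{-L/2})$. Absorbing the term in $\zeta^2$, we obtain
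\begin{equation}\label{eq:decay}
\|\beta\|_{L^2(B_R)}^2\le C_R\big(e^{-L/2}L^{N+2}+o(1)\big)\big(1+e(4Lr)\big)^2.
\end{equation}
Note that $\beta=d^c(h_r-b)-d(\theta_0+\theta_1)$.

We use \eqref{eq:decay} twice. First take $R=1$ and one large $L$. For all small $r$,
$$e(r)\le\|\beta\|_{L^2(B_1)}+\|\nabla b\|_{L^2(B_1)}\le\tfrac12e(4Lr)+C.$$
By iteration, $e(r)$ stays bounded as $r\to0$. Now take the given $R$, choose $L$ large, and then choose $r$ small. The right side of \eqref{eq:decay} becomes less than $\delta^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Since $Z$ is compact, it remains to show that $\pi$ is injective. Suppose that $\pi(x')=\pi(x)=y$ with $x'\ne x$. Write $|F|_h^2=|F|^2e^{-h_r}$. Take $b,\theta$ from Lemma \ref{lem:gauge} on $B_{R+2}$, and put
$$F=\xi\,e^{(h_r-b+\ii\theta)/2},\qquad \xi=\min\{1,(R+1-\rho)_+\}.$$
Then $|F|_h^2=\xi^2e^{-b}$. For real $w$ we have $\bar\partial(w+\ii\theta)=\ii(d\theta-d^cw)^{0,1}$. Hence, with $C$ independent of $R$ and $\delta\le1$,
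$$\int|F|_h^2\,d\mu\le C,\qquad \int|\bar\partial F|_h^2\,d\mu\le C(\delta^2+R^Ne^{-R^2/2}).$$

Remove from $U$ the zero set of a non-zero holomorphic function vanishing on $\cS\cap U$. What remains is a Stein manifold, on which $\ddb h_r+\Ric(\omega_r)\ge\frac12\omega_r$. H\"ormander's estimate holds there for any K\"ahler metric, complete or not \cite{De}. It gives a holomorphic function $\Phi$ with
\begin{equation}\label{eq:horm}
\int|\Phi-F|_h^2\,d\mu\le C(\delta^2+R^Ne^{-R^2/2}).
\end{equation}
Since $\omega\ge c\,\omega_Y$, $\Phi$ is square integrable for $\omega_Y^m$. So it extends holomorphically to the regular part of $U$, and by normality to $U$.

Let $\nabla\Phi=\partial\Phi-\Phi\,\partial h_r$. The functions $|\Phi|_h$ and $|\nabla\Phi|_h$ are locally bounded on $\pi^{-1}(U)$, because $\omega\ge c\,\omega_Y$ and $h$ is locally Lipschitz. On $Y^\circ$ they satisfy the usual Bochner formulas
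$$\Box|\Phi|_h^2=|\nabla\Phi|_h^2-m|\Phi|_h^2,\qquad \Box|\nabla\Phi|_h^2\ge-C|\nabla\Phi|_h^2.$$
Lemma \ref{lem:removal} and the mean value inequality give
$$\sup_{B_1(z)}\big(|\Phi|_h^2+|\nabla\Phi|_h^2\big)\le C\int_{B_3(z)}|\Phi|_h^2\,d\mu\qquad(z=x,x').$$
Take $R$ large, $\delta$ small, and then $r$ small. On $B_1(x)$, $|\Phi|_h$ is uniformly Lipschitz, and it is $L^2$-close to $e^{-\rho^2/4}$ by \eqref{eq:horm}. So $|\Phi|_h(x)\ge\frac12$. On $B_3(x')$ we have $F=0$, so $|\Phi|_h(x')\le\frac14$. These two values are $|\Phi(y)|e^{-h_r(x)/2}$ and $|\Phi(y)|e^{-h_r(x')/2}$. Hence $h(x)<h(x')$. Exchanging $x$ and $x'$ gives the opposite inequality, a contradiction.
\end{proof}

\section{Gromov-Hausdorff limits}

Let $(W,\omega_W)$ be a compact K\"ahler manifold of dimension $n$. Let $q:W\to X$ be a bimeromorphic fibration and $f:X\to Y$ a fibration. We also write $f$ for the composite $W\to Y$. Put $m=\dim Y$ and $k=n-m$. Fix K\"ahler forms $\omega_X$ and $\omega_Y$, and put
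$$\kappa=q^*\omega_X,\qquad \chi=f^*\omega_Y,\qquad V=\int_Y\omega_Y^m.$$
Let $\cS\subset Y$ be a proper analytic subset containing the singular points of $Y$ and the critical values of $W\to Y$. We identify metrics on $X$ with their pull-backs to $W$.

\begin{theo}\label{th:conv}
Let $\eps_j\in(0,\frac12]$ tend to zero. Let $\omega_j$ be admissible metrics on $X$ with
\begin{equation}\label{eq:seq}
\omega_j=(1-\eps_j)\chi+\eps_j\kappa+\ddb\varphi_j,\qquad \omega_j^n=V_je^{\varphi_j}\Omega_j,\qquad V_j=\int_W\omega_j^n.
\end{equation}
Assume that the densities of the measures $\Omega_j$ converge in $L^p(W)$, for some $p>1$, to that of a measure $\Omega$. Assume also that $f_*\Omega$ is a smooth positive volume form on $Y^\circ$. Then
\begin{equation}\label{eq:limit}
\omega^m=Ve^\psi f_*\Omega,\qquad \omega=\omega_Y+\ddb\psi>0,
\end{equation}
has a unique bounded smooth solution $\psi$ on $Y^\circ$. The metric $\omega$ is admissible, $\varphi_j\to f^*\psi$ in $L^1$, and $d_{\omega_j}\to f^*d_\omega$ uniformly on $X\times X$.
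\end{theo}

If $m=0$, the metric conclusion means that the diameters tend to zero. We put $\mu_j=\omega_j^n/V_j$ and $d_j=d_{\omega_j}$. The proof takes three lemmas.

\begin{lemm}\label{lem:apriori}
We have $|\varphi_j|\le C$, $\chi\le C\omega_j$ and $\diam(X,d_j)\le C$.
\end{lemm}
\begin{proof}
The $\varphi_j$ are $C\omega_W$-plurisubharmonic, so $\varphi_j-\sup\varphi_j$ is bounded in every $L^{p'}$, $p'<\infty$. Since $\int e^{\varphi_j}\Omega_j=1$, Jensen's inequality gives $|\sup\varphi_j|\le C$. So the densities of $\mu_j$ are bounded in $L^p$. The uniform version of Ko\l odziej's estimate \cite[Theorem A]{DGG} bounds the oscillation of a potential in terms of such a bound on its normalized Monge-Amp\`ere measure, for all big semipositive background forms below $C\omega_W$. Hence $|\varphi_j|\le C$.

Put $w=\tr_{\omega_j}\chi$. It is bounded for each $j$, because $\omega_j\ge c_j\omega_X$. Locally $\omega_Y$ is the restriction of an ambient K\"ahler metric. So the Chern-Lu inequality gives $\Box\log w\ge-1-Aw$ on the smooth locus of $\omega_j$, with $A$ independent of $j$. Let $\sigma_j$ be a function as in \eqref{eq:barrier} for this locus. For $0<\delta\le c_j$,
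$$\Box\big(\log w-2(A+1)\varphi_j+\delta\sigma_j\big)\ge w-C.$$
Apply the maximum principle and let $\delta\to0$. This gives $w\le C$.

For the diameter we regard distance functions as Sobolev functions on $W$, as in \cite{Li,GGZ}. A $1$-Lipschitz function $u$ on $(X,d_j)$ satisfies
\begin{equation}\label{eq:lip}
2\ii\partial u\wedge\bar\partial u\le\omega_j
\end{equation}
outside an analytic subset of $W$. Hence $u\in W^{1,2}(W)$, with uniformly bounded energy. The local potentials of $\omega_j$ are uniformly bounded. So Jensen's formula gives, for small balls of $\omega_W$,
$$r^{2-2n}\int_{B_r}|du|^2_{\omega_W}\omega_W^n\le Cr^{2-2n}\int_{B_r}\omega_j\wedge\omega_W^{n-1}\le C|\log r|^{-1}.$$
Thus the mean oscillation of $u$ on small balls is uniformly small. Let $\bar u$ be the mean of $u$ on $(W,\omega_W)$. The John-Nirenberg and H\"older inequalities give $\int e^{\lambda|u-\bar u|}d\mu_j\le C_\lambda$ for every $\lambda$.

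Suppose that $D=\diam(X,d_j)\ge1$, and let $u$ be a distance function with oscillation $D$. Then $|u-\bar u|\ge D/2-1$ on some unit ball of $d_j$. By Bishop-Gromov, this ball has measure at least $C^{-1}e^{-CD}$. Taking $\lambda>2C$ bounds $D$.
\end{proof}

\begin{lemm}\label{lem:potential}
Equation \eqref{eq:limit} has a unique bounded smooth solution $\psi$ on $Y^\circ$. It satisfies \eqref{eq:class}, and $\varphi_j\to f^*\psi$ in $L^1$. With $\mu=\omega^m/V$, every smooth $(1,1)$-form $\beta$ with compact support in $Y^\circ$ satisfies
\begin{equation}\label{eq:trace}
\int\tr_{\omega_j}f^*\beta\,d\mu_j\to\int\tr_\omega\beta\,d\mu.
\end{equation}
\end{lemm}
\begin{proof}
Along a subsequence, $\varphi_j$ converges in every $L^{p'}$, $p'<\infty$, to a bounded $\chi$-plurisubharmonic function $\varphi$. It is constant on the smooth fibres, so $\varphi=f^*\psi$ over $Y^\circ$. If $m=0$, the constant is fixed by $\int e^\varphi\Omega=1$, so assume $m>0$. By Lemma \ref{lem:apriori}, the current $\omega=\omega_Y+\ddb\psi$ is at least $c\,\omega_Y$. Put
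$$u_j=\varphi_j-(1-\eps_j)\varphi,\qquad \hat\omega_j=(1-\eps_j)(\chi+\ddb\varphi)+\eps_j\kappa,\qquad R_a=\sum_{i=0}^a\omega_j^i\wedge\hat\omega_j^{a-i}.$$
Products are taken in the sense of Bedford and Taylor.

Let $V_F>0$ be the integral of $\kappa^k$ over a smooth fibre. Then $V_j=(1+O(\eps_j))\binom nm VV_F\,\eps_j^k$. Expanding in $\eps_j$, we see that $\hat\omega_j^n/V_j$ converges in total variation to
$$\nu=(VV_F)^{-1}(\chi+\ddb\varphi)^m\wedge\kappa^k.$$
This measure does not charge pluripolar sets, and the $\varphi_j$ are uniformly bounded. So $\int\varphi_j\,d\nu\to\int\varphi\,d\nu$ (cf. \cite[Lemma 5.2]{Ce}). Also $\int u_j\,d\mu_j\to0$ by H\"older's inequality. Hence
$$I_j:=V_j^{-1}\int\ii\partial u_j\wedge\bar\partial u_j\wedge R_{n-1}=V_j^{-1}\int u_j(\hat\omega_j^n-\omega_j^n)\to0.$$

Let $\eta$ be a real smooth function with compact support in a coordinate ball of $Y^\circ$. Let $\gamma$ be a constant positive $(1,1)$-form there, and let $l\in\{0,1\}$. The pull-backs of $\gamma$ and $\ii\partial\eta\wedge\bar\partial\eta$ are at most $C\chi\le C'\omega_j$. Integration by parts and the Cauchy-Schwarz inequality give
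$$\Big|\int\eta\,\gamma^l\wedge(\omega_j^{n-l}-\hat\omega_j^{n-l})\Big|=\Big|\int\partial\eta\wedge\bar\partial u_j\wedge\gamma^l\wedge R_{n-l-1}\Big|\le CV_jI_j^{1/2}.$$
Divide by $V_j$ and expand $\hat\omega_j^{n-l}$ in $\eps_j$. For $l=0$ we obtain \eqref{eq:limit} in the weak sense. For $l=1$ we obtain, by linearity,
$$nV_j^{-1}\int f^*\beta\wedge\omega_j^{n-1}\to mV^{-1}\int\beta\wedge\omega^{m-1},$$
which is \eqref{eq:trace}.

Since $\omega\wedge\omega_Y^{m-1}\le C\omega^m$, the Laplacian of $\psi$ is locally bounded on $Y^\circ$. A weak solution with bounded Laplacian and positive H\"older continuous right side satisfies an interior $C^{2,\alpha}$-estimate \cite{Wa}. So $\psi$ is smooth.

Let $\psi'$ be another solution, and take $\sigma$ from \eqref{eq:barrier}. The function $(1-\delta)\psi+\delta\sigma-\psi'$ has a maximum in $Y^\circ$, where $(1-\delta)^me^\psi\le e^{\psi'}$. Letting $\delta\to0$ gives $\psi\le\psi'$. By symmetry $\psi=\psi'$. In particular, the whole sequence converges.
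\end{proof}

Along a subsequence, $(X,d_j,\mu_j)$ converges to a compact $\RCD(-1,2n)$ space $(Z,d,\mu_Z)$. Embed $Y$ in some $\RR^l$ by smooth functions. The maps $f:(X,d_j)\to Y$ are uniformly Lipschitz, so we may assume that they converge to a continuous surjection $\pi:Z\to Y$. Then $\pi_*\mu_Z=\mu$. In particular, $Z^\circ=\pi^{-1}(Y^\circ)$ has full measure and is dense. Let $d^\circ$ be the Riemannian distance of $(Y^\circ,\omega)$.

\begin{lemm}\label{lem:isom}
The map $\pi:(Z^\circ,d)\to(Y^\circ,d^\circ)$ is an isometry.
\end{lemm}
\begin{proof}
Let $z\in Z^\circ$ and $z_j\to z$. The functions $u_j=d_j(z_j,\cdot)$ are bounded in $L^\infty\cap W^{1,2}(W)$. Along a subsequence they converge, weakly in $W^{1,2}$ and strongly in $L^2$, to a function $u$. By weak lower semicontinuity, \eqref{eq:lip} gives
$$2\ii\partial u\wedge\bar\partial u\le f^*\omega\qquad\text{over }Y^\circ.$$
So $du$ vanishes along the fibres, which are connected. Therefore $u=v\circ f$, where $v$ is $1$-Lipschitz for $d^\circ$. By H\"older's inequality, $\int|u_j-v\circ f|\,d\mu_j\to0$. Passing to $Z$, we find that $d(z,\cdot)=v\circ\pi$ on $Z^\circ$. Hence $d(z,z')\le d^\circ(\pi z,\pi z')$ on $Z^\circ$. In particular $\pi$ is injective there, and we identify $Z^\circ$ with $Y^\circ$. This finishes the case $m=0$.

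Now let $v\in C_c^\infty(Y^\circ)$. It is Lipschitz on $Z$. Let $|Dv|$ be its weak gradient, which equals its slope for $d$. Since $d\le d^\circ$, we have $|Dv|\ge|\nabla v|_\omega$. On the other hand, lower semicontinuity of the energy and \eqref{eq:trace} give
$$\int|Dv|^2d\mu\le\liminf\int|\nabla(v\circ f)|_{\omega_j}^2d\mu_j=\int|\nabla v|_\omega^2\,d\mu.$$
So $|Dv|=|\nabla v|_\omega$ almost everywhere. This identity extends to the $W^{1,2}$-closure of $C_c^\infty(Y^\circ)$. By \eqref{eq:cutoff}, the closure contains $\min\{d^\circ(z,\cdot),L\}$ for all $z\in Y^\circ$ and $L>0$. By the Sobolev-to-Lipschitz property, these functions are $1$-Lipschitz for $d$. Hence $d^\circ\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:conv}]
By Lemma \ref{lem:isom}, $Z$ is the completion of $(Y^\circ,\omega)$, with a constant multiple of its volume measure. The weak Bochner inequality of $Z$, applied to $C_c^\infty(Y^\circ)$, gives $\Ric(\omega)\ge-\omega$. By Proposition \ref{prop:adm}, $\omega$ is admissible and $\pi$ is a homeomorphism. Since $f\to\pi$ and $\pi^{-1}$ is uniformly continuous, $d_j\to f^*d_\omega$ uniformly. The limit does not depend on the subsequence.
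\end{proof}

\section{Proof of Theorem \ref{th:1}}

Choose $\omega_Y$ so that $\chi=f^*\omega_Y$ represents $T^{-1}[\omega_0]-c_1(M)$. Choose a smooth volume form $\Omega$ with $\Ric(\Omega)=T^{-1}\omega_0-\chi$. Put $\eps=t^{-1}-T^{-1}$ and $\tilde\omega_\eps=t^{-1}\omega_t$. Then \eqref{eq:main} becomes
\begin{equation}\label{eq:eps}
\tilde\omega_\eps=\chi+\eps\omega_0+\ddb\varphi_\eps,\qquad \tilde\omega_\eps^n=V_\eps e^{\varphi_\eps}\Omega,\qquad V_\eps=\int_M(\chi+\eps\omega_0)^n,
\end{equation}
and $\Ric(\tilde\omega_\eps)\ge-\tilde\omega_\eps$. Apply Theorem \ref{th:conv} with $W=X=M$ and $\kappa=\chi+\omega_0$. This proves (1) and (2), with $\omega_T=T\omega$.

We turn to (3). If $m=n$, the bound $\chi\le C\tilde\omega_\eps$ and \eqref{eq:eps} give two-sided bounds for $\tilde\omega_\eps$ locally over $Y^\circ$, and interior regularity applies. If $m=0$, Yau's estimates \cite{Yau} apply uniformly to $\eps^{-1}\tilde\omega_\eps\in[\omega_0]$. So assume $0<m<n$. All estimates below are locally uniform over $Y^\circ$.

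By Yau's theorem and the implicit function theorem, there is a smooth function $w_F$ on $f^{-1}(Y^\circ)$ such that $\omega_F=\omega_0+\ddb w_F$ is K\"ahler on each fibre and
$$\omega_F^k\wedge f^*(f_*\Omega)=V_F\,\Omega,\qquad \int_{M_y}w_F\,\omega_0^k=0,\qquad V_F=\int_{M_y}\omega_0^k.$$
Then $\Ric(\omega_F|_{M_y})=T^{-1}\omega_0|_{M_y}$. Put
$$\hat\omega=f^*\omega+\eps\omega_F,\qquad u=\varphi_\eps-f^*\psi-\eps w_F.$$
Over a compact subset of $Y^\circ$, $\hat\omega$ is K\"ahler for small $\eps$. By \eqref{eq:limit} and \eqref{eq:eps},
\begin{equation}\label{eq:u}
\tilde\omega_\eps=\hat\omega+\ddb u,\qquad \log(\tilde\omega_\eps^n/\hat\omega^n)=u+\eps G_\eps,
\end{equation}
where $G_\eps$ is bounded in $C^\infty_{\rm loc}$. We write $\Box$ and $\hat\Box$ for the operators of $\tilde\omega_\eps$ and $\hat\omega$.

The next two lemmas adapt arguments of Tosatti \cite{To} and Tosatti-Weinkove-Yang \cite{TWY}; see \cite{ZZ,Zh} for earlier adaptations to \eqref{eq:main}. Let $\bar\varphi$ be the fibre average of $\varphi_\eps$ with respect to $\omega_0^k$, and put $w=\eps^{-1}(\varphi_\eps-\bar\varphi)$.

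\begin{lemm}\label{lem:equiv}
We have $|w|\le C$ and $C^{-1}\hat\omega\le\tilde\omega_\eps\le C\hat\omega$. Moreover $u\to0$ locally uniformly.
\end{lemm}
\begin{proof}
We have $\tilde\omega_\eps^k\wedge\chi^m\le C\tilde\omega_\eps^n\le C\eps^k\Omega$. So $(\omega_0+\ddb w)^k\le C\omega_0^k$ on each fibre, and Yau's $C^0$-estimate bounds $w$. Next,
$$\ddb\bar\varphi=V_F^{-1}f_*(\ddb\varphi_\eps\wedge\omega_0^k)\ge-C\omega_Y.$$
Hence $-\Box w\ge\tr_{\tilde\omega_\eps}\omega_0-C/\eps$. Let $\eta$ be a cutoff function on $Y^\circ$. For a large constant $A$, the Chern-Lu inequality gives
$$\Box\big(\log(\eta^2\eps\tr_{\tilde\omega_\eps}\omega_0)-Aw\big)\ge\tr_{\tilde\omega_\eps}\omega_0-C/\eps-C/\eta^2.$$
By the maximum principle, $\eta^2\eps\omega_0\le C\tilde\omega_\eps$. So $\hat\omega\le C\tilde\omega_\eps$, and \eqref{eq:u} gives the reverse bound. In particular $\ddb\varphi_\eps$ is locally bounded. Thus $\varphi_\eps$ is locally bounded in $C^{1,\alpha}$, and its $L^1$-convergence is locally uniform.
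\end{proof}

\begin{lemm}\label{lem:c0}
$|\tilde\omega_\eps-\hat\omega|_{\hat\omega}\to0$ locally uniformly.
\end{lemm}
\begin{proof}
Let $\lambda_i$ be the eigenvalues of $\tilde\omega_\eps$ with respect to $\hat\omega$. By \eqref{eq:u},
$$\sum(\lambda_i-1-\log\lambda_i)=\hat\Box u-u-\eps G_\eps.$$
Integrate this against $\eta\,\eps^{-k}\hat\omega^n$, where $\eta$ is a cutoff on $Y^\circ$. Since $\hat\Box\eta$ is bounded, the integral tends to zero. So $\lambda_i\to1$ in $L^2_{\rm loc}(\Omega)$, and $H=\tr_{\tilde\omega_\eps}f^*\omega$ tends to $m$ in $L^1_{\rm loc}(\Omega)$. By the Chern-Lu inequality, $\Box H\ge-C$. A $\tilde\omega_\eps$-ball of small fixed radius $r$ has normalized volume bounded below, by Bishop-Gromov and the diameter bound. The mean value inequality for $(H-m)_+$ on such a ball gives $H\le m+Cr^2+o(1)$ at its center. Since $r$ is arbitrary,
\begin{equation}\label{eq:H}
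H\le m+o(1)\qquad\text{locally uniformly}.
\end{equation}

Take any points $x_\eps\to x_0\in M_y$, where $y\in Y^\circ$. Center the base coordinates at $f(x_\eps)$ and dilate them by $\eps^{-1/2}$. In the resulting local product coordinates, $\eps^{-1}\tilde\omega_\eps$ is uniformly equivalent to the Euclidean metric, and its determinant is bounded in $C^\alpha$. By \cite{Wa}, a subsequence converges locally uniformly to a continuous K\"ahler form $\omega'$ on $\CC^m\times M_y$. At the same time $\eps^{-1}\hat\omega\to\omega_E+\omega_{F,y}$, where $\omega_E$ is the constant form $\omega(y)$ and $\omega_{F,y}=\omega_F|_{M_y}$.

We have $\eps^{-1}\tilde\omega_\eps=\eps^{-1}f^*(\omega_Y+\ddb\bar\varphi)+\omega_0+\ddb w$, and the first term is bounded in the new coordinates. So we may assume that $w\to w'$ in $C^1_{\rm loc}$ and that
$$\omega'=\gamma+\omega_0|_{M_y}+\ddb w',$$
where $\gamma$ is a form on $\CC^m$ and $w'$ has average zero on each slice $\{z\}\times M_y$. By \eqref{eq:u} and \eqref{eq:H},
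$$\omega'^n=(\omega_E+\omega_{F,y})^n,\qquad \tr_{\omega'}\omega_E\le m.$$
On a slice, $\omega'^k/\omega_{F,y}^k=\binom nm\omega_E^m\wedge\omega'^k/\omega'^n$. This is the product of the $m$ non-zero eigenvalues of $\omega_E$ with respect to $\omega'$, so it is at most $1$. The two volume forms on the slice have the same integral, hence they are equal. Uniqueness for the Monge-Amp\`ere equation gives $w'(z,\cdot)=w_F|_{M_y}$ for every $z$. Thus $\omega'=\gamma+\omega_{F,y}$, with $\gamma^m=\omega_E^m$ and $\tr_\gamma\omega_E\le m$. This forces $\gamma=\omega_E$. The two limits agree, which proves the lemma.
\end{proof}

Smooth collapsing was proved for Calabi-Yau metrics by Hein and Tosatti \cite{HT}, and for immortal K\"ahler-Ricci flows by Hein, Lee and Tosatti \cite{HLT}, by constructing asymptotic expansions. Since we need no expansion, we can use an energy estimate for derivatives along fixed vector fields.

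\begin{lemm}\label{lem:smooth}
We have $u\to0$ in $C^\infty_{\rm loc}$. For every smooth vector field $\xi$ tangent to the fibres, $\eps^{-1}\xi u\to0$ in $C^\infty_{\rm loc}$.
\end{lemm}
\begin{proof}
Let $B_2\Subset Y^\circ$ be a coordinate ball, with real coordinate fields $\partial_a$. Trivialize $f$ smoothly near its closure, so that $f^{-1}(B_2)=B_2\times F$. Let $\xi_1,\xi_2,\dots$ be finitely many vector fields spanning $TF$. Sobolev norms will refer to a fixed product metric. Let $Dv$ be the list
$$v,\quad \partial_av,\quad \partial_a\partial_bv,\quad \eps^{-1/2}\partial_a\xi_iv,\quad \eps^{-1}\xi_iv,\quad \eps^{-1}\xi_i\xi_jv.$$
Call an operator \emph{controlled} if it is a combination of the entries of $D$ whose coefficients are bounded in $C^\infty$ uniformly in $\eps$. The commutator of a controlled operator with $\partial_a$ or $\xi_i$ is controlled.

Split $T^{1,0}M$ into the vertical bundle and its $\omega_F$-orthogonal complement. Let $P$ be multiplication by $\eps^{-1/2}$ on the first summand and the identity on the second. The Hermitian form $P^*\hat\omega$ is uniformly positive and bounded in $C^\infty$. For $(1,0)$-fields $e,e'$ we have
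$$\partial\bar\partial v(e,\bar e')=e\bar e'v-[e,\bar e']^{0,1}v.$$
Take $e,e'$ among the vertical fields and the horizontal lifts of the holomorphic coordinate fields. Then the bracket is vertical. It follows that the components of $P^*(\ddb v)$ are controlled operators. In particular $\hat\Box$ is controlled.

\medskip\noindent
{\bf Claim}: If $v$ has compact support in $B_2\times F$, then $\|Dv\|_{H^l}\le C_l\|\hat\Box v\|_{H^l}$ for all $l\ge0$.

\medskip
By Stokes' theorem, $\int|\ddb v|_{\hat\omega}^2\,\hat\omega^n=\int(\hat\Box v)^2\hat\omega^n$. The form $\eps^{-k}\hat\omega^n$ is uniformly equivalent to the fixed volume form. So $\|P^*(\ddb v)\|\le C\|\hat\Box v\|$ in $L^2$. The vertical trace of $P^*(\ddb v)$ is $\eps^{-1}$ times the fibre Laplacian of $v$. The elliptic estimate on the closed fibres therefore gives
$$\|\xi_iv\|+\|\xi_i\xi_jv\|\le C\eps\|\hat\Box v\|.$$
Integrating by parts twice, we deduce
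$$\|\partial_a\xi_iv\|^2\le C\eps\,\|\partial_a^2v\|\,\|\hat\Box v\|.$$
The sum of the diagonal horizontal components is $\frac14\sum\partial_a^2v$ plus a bounded combination of $\partial_a\xi_iv$, $\xi_i\xi_jv$ and $\xi_iv$. So $J=\|\sum\partial_a^2v\|=(\sum\|\partial_a\partial_bv\|^2)^{1/2}$ satisfies
$$J\le C\|\hat\Box v\|+C(J\,\|\hat\Box v\|)^{1/2}.$$
Hence $J\le C\|\hat\Box v\|$. With the Poincar\'e inequality on $B_2$, this proves the claim for $l=0$. For $l\ge1$, apply the case $l-1$ to $\partial_av$ and $\xi_iv$. The commutators with $D$ and $\hat\Box$ are controlled, so
$$\|Dv\|_{H^l}\le C\|\hat\Box v\|_{H^l}+C\|Dv\|_{H^{l-1}}.$$
The claim follows by induction.

\medskip
Put $A=(P^*\hat\omega)^{-1}P^*(\ddb u)$. Its components are controlled operators applied to $u$, and $\|A\|_{L^\infty}\to0$ by Lemma \ref{lem:c0}. Equation \eqref{eq:u} reads
\begin{equation}\label{eq:Q}
\hat\Box u=u+\eps G_\eps+Q(A),\qquad Q(A)=\tr A-\log\det(1+A).
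\end{equation}
Put $\cN_l(r)=\|Du\|_{H^l(B_r\times F)}$. We show by induction that $\cN_l(r)\to0$ for every $r<2$.

Both $u$ and $\hat\Box u$ tend to zero uniformly. By Caccioppoli's inequality, $|\nabla u|_{\hat\omega}\to0$ in $L^2_{\rm loc}$. The claim, applied to $\eta u$ with $\eta$ a cutoff on $B_2$, gives the case $l=0$.

Let $l\ge1$ and $1\le r<R\le2$. Choose $\eta$ supported in $B_R$ and equal to $1$ on $B_r$. Since $\eta$ comes from the base, $[\hat\Box,\eta]u$ is a combination of $u$, $\partial_au$ and $\xi_iu$ with no negative powers of $\eps$. The $H^l(B_R\times F)$-norms of these functions are at most $C\cN_{l-1}(R)$. So the claim gives
$$\cN_l(r)\le C\|\hat\Box u\|_{H^l(B_R\times F)}+C(R-r)^{-l-2}\cN_{l-1}(R).$$
The function $Q$ vanishes to second order at $0$. The Gagliardo-Nirenberg-Moser inequality on $B_R\times F$ therefore gives
$$\|Q(A)\|_{H^l}\le C\|A\|_{L^\infty}\|A\|_{H^l}\le o(1)\,\cN_l(R),$$
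uniformly in $R\in[1,2]$. By \eqref{eq:Q}, for small $\eps$ and all such $r,R$,
$$\cN_l(r)\le\tfrac12\cN_l(R)+C(R-r)^{-l-2}\big(\cN_{l-1}(R)+\eps\big).$$
For each $\eps$, $\cN_l(2)$ is finite. So the standard iteration over radii between $r$ and $R$ removes the first term on the right, at the cost of a larger $C$. This completes the induction. The lemma follows from Sobolev embedding.
\end{proof}

Lemma \ref{lem:smooth} gives $\tilde\omega_\eps\to f^*\omega$ and $\eps^{-1}\tilde\omega_\eps|_{M_y}\to\omega_F|_{M_y}$ smoothly. Since $(T-t)^{-1}\omega_t=(T\eps)^{-1}\tilde\omega_\eps$, Theorem \ref{th:1} is proved.

The same proof, with $T^{-1}=0$, applies when $T=\infty$ and $K_M$ is semi-ample. It shows that $t^{-1}\omega_t$ converges smoothly away from the singular fibres, which is the last assertion of \cite[Conjecture 4.7]{LT} for such $M$.

We end this section with the example announced in the introduction.

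\begin{prop}\label{prop:example}
There is a K\"ahler surface $(M,\omega_0)$ with $T=1$ such that
$$(1-t)^{-1/2}\sup_{y\in Y}\diam_{d_t}M_y\to\infty\qquad\text{as }t\to1.$$
\end{prop}
\begin{proof}
Let $M$ be the blow-up of $\PP^1\times\PP^1$ at a point, and let $f:M\to\PP^1$ be one of the rulings. Since $M$ is a del Pezzo surface, we can take $\omega_0$ in the class $c_1(M)+f^*[\omega_{FS}]$. Then $T=1$. By Lemma \ref{lem:c0}, $(1-t)^{-1}\omega_t$ converges near a smooth fibre $M_y$ to the product of $\CC$ with $(M_y,\omega_F)$. So
$$(1-t)^{-1/2}\diam_{d_t}M_y\to\diam(M_y,\omega_F).$$
Near the node of the singular fibre, $f=z_1z_2$. The area form $\omega_F|_{M_y}$ has fixed total mass and is proportional to $\Omega/f^*(\ii dy\wedge d\bar y)$. Thus, on the annulus $|y|<|z_1|<1$, the metric is uniformly equivalent to $|\log|y||^{-1}|dz_1/z_1|^2$. Hence $\diam(M_y,\omega_F)\ge c\,|\log|y||^{1/2}$, which is unbounded as $y\to0$.
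\end{proof}

\section{The Analytic Minimal Model Program beyond the first singular time}

In this section we prove Theorem \ref{th:2}. We use the parameter $s=1/t$, and we identify a divisor with $2\pi$ times its current of integration. We quote two results.

\begin{theo}[{\cite[Theorems 1.4 and 1.5]{HX}, \cite{HW}}]\label{th:mmp}
The $K_M$-minimal model program with scaling of $[\omega_0]$ can be run and terminates. That is, there is a finite sequence of flips and divisorial contractions $M=M_0\dashrightarrow\cdots\dashrightarrow M_I$ of compact K\"ahler spaces with klt singularities, and there are numbers $\infty=s_0>s_1\ge\cdots\ge s_{I+1}\ge0$, as follows.

Let $\beta_i$ be the transform of $[\omega_0]$ on $M_i$. For finite $s\in[s_{i+1},s_i]$, the class $K_{M_i}+s\beta_i$ is nef. If $s>0$, it is the pull-back of a K\"ahler class by a fibration. The step $M_{i-1}\dashrightarrow M_i$ is trivial for $K_{M_{i-1}}+s_i\beta_{i-1}$. Either $s_{I+1}=0$, or $M_I$ is a Mori fibre space and $K_{M_I}+s_{I+1}\beta_I$ is trivial on its fibres.
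\end{theo}

\begin{theo}[{\cite[Theorem 1.1 and Corollary 1.1]{GSS}, \cite[Theorem 1.2]{CCHSTT}}]\label{th:gss}
Let $X$ be a normal compact K\"ahler space with klt singularities. Let $\Omega_X$ be the measure defined by a smooth Hermitian metric on $K_X$. Let $\omega$ be a positive current with bounded potentials in a K\"ahler class, with $\omega^n/\Omega_X\in L^p(\Omega_X)$ for some $p>1$. If $\omega$ is a smooth K\"ahler metric with $\Ric(\omega)\ge-\omega$ on all of $X_{\rm reg}$, then $\omega$ is admissible.
\end{theo}

The reference \cite{CCHSTT} supplies the lower bound in \eqref{eq:class}.

We first describe the models. Let $W$ be a K\"ahler common resolution of the $M_i$, with maps $q_i:W\to M_i$ whose exceptional divisors together have simple normal crossings. By the negativity lemma,
\begin{equation}\label{eq:zariski}
K_W+s\,q_0^*[\omega_0]=P_s+[E_s],\qquad P_s=q_i^*(K_{M_i}+s\beta_i)\qquad(s\in[s_{i+1},s_i]).
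\end{equation}
Here $E_s$ is an effective $q_i$-exceptional $\RR$-divisor, affine in $s$ on each interval. The decompositions agree at common endpoints. The class $K_M+s[\omega_0]$ has volume $P_s^n$, and $\tau=1/s_{I+1}$.

Let $f^s:W\to Y^s$ be the fibration defined by $P_s$. In case (4) of Theorem \ref{th:2} we include $s=0$. An irreducible subvariety $\Gamma$ of dimension $d\ge1$ is mapped to a point exactly when $P_s\cdot[\omega_W]^{d-1}\cdot\Gamma=0$. This number is non-negative and affine on $[s_{i+1},s_i]$. So on a non-empty open interval $(s_{i+1},s_i)$, $f^s$ is a fixed bimeromorphic map $q:W\to X$. At the endpoints, $f^s$ factors through $q$.

\begin{lemm}\label{lem:klt}
The space $X$ has klt singularities.
\end{lemm}
\begin{proof}
Let $\varpi:M_i\to X$ be the induced map. It is crepant for the generalized klt pair defined by $s\omega_0$, so $X$ has rational singularities \cite{DHY}. Hence $R^1\varpi_*{\mathcal O}=0$. The class $K_{M_i}+s\beta_i$ comes from $X$ for two values of $s$, so the class of $K_{M_i}$ does too. Thus a Cartier multiple of $K_{M_i}$ has torsion Chern class on each fibre of $\varpi$. By the exponential sequence, a further multiple is trivial near that fibre. Therefore $K_X$ is ${\mathbb Q}$-Cartier and $K_{M_i}=\varpi^*K_X$.
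\end{proof}

Next we define the metrics. Choose a K\"ahler form on $Y^s$ whose pull-back $\chi_s$ represents $P_s$. By \eqref{eq:zariski}, there is a measure $\Omega_s$ on $W$, unique up to a constant factor, with
\begin{equation}\label{eq:Omega}
\Ric(\Omega_s)=s\,q_0^*\omega_0-\chi_s-E_s.
\end{equation}
Locally its density is $\prod|z_j|^{2a_j}$ times a smooth positive function, where the $a_j\ge0$ are the coefficients of $E_s$. Over a Zariski open subset of $Y^s$, the map $f^s$ is a submersion on $W$ and on every stratum of $E_s$. There $f^s_*\Omega_s$ is smooth and positive.

We define $\omega^s$ to be the solution of \eqref{eq:limit} on $Y^s$ with $\Omega=\Omega_s$. Its existence is shown below. It does not depend on the choices: adding $\ddb v$ to $\chi_s$ multiplies $\Omega_s$ by $e^v$ and replaces $\psi$ by $\psi-v$. When $f^s$ is bimeromorphic, \eqref{eq:Omega} gives
\begin{equation}\label{eq:rics}
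\Ric(\omega^s)=-\omega^s+s\,q_0^*\omega_0
\end{equation}
on a Zariski open set.

\begin{lemm}\label{lem:interior}
For $s\in(s_{i+1},s_i)$, the metric $\omega^s$ exists and is admissible on $X$.
\end{lemm}
\begin{proof}
For $i=0$ this is the smooth solution on $M$, so we may assume that $n\ge2$. Let $\theta$ be the chosen K\"ahler form on $X$. Let $X^\circ$ be the set over which $q$ is an isomorphism. Its complement has codimension at least two and contains $q(E_s)$. By \cite{EGZ} and \cite[Appendix B]{BBEGZ}, there is a solution $\omega^s=\theta+\ddb\varphi$ with $\varphi$ bounded and smooth on $X^\circ$. It need not be smooth on $X_{\rm reg}$, so we approximate it by regularized maxima, as is done in \cite{GSS}.

Write $(\omega^s)^n=e^{\varphi-G}\Omega_X$ and $\theta'=\theta+\Ric(\Omega_X)$. By \eqref{eq:rics}, $\theta'+\ddb G\ge0$ on $X^\circ$. Since $X$ is normal, $G$ extends to a $\theta'$-plurisubharmonic function on $X$, and so it is bounded above. Choose $\lambda>0$ with $\theta'+\lambda\theta\ge\theta$. Take $\sigma$ as in \eqref{eq:barrier} for $X^\circ$ and $\theta$. Put $\Lambda=1+\lambda$, $F=G+\lambda\varphi$ and
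$$F_j=\widetilde{\max}\big\{(1-j^{-1})F+j^{-1}\sigma,\,-j\big\},$$
where $\widetilde{\max}$ is a fixed regularized maximum. Each $F_j$ is $(\theta'+\lambda\theta)$-plurisubharmonic. It is constant near $X\setminus X^\circ$, and hence smooth. Moreover $F_j\to F$ on $X^\circ$, and $e^{-F_j}\le Ce^{-F-\sigma/j}$. The measure $e^{-F}\Omega_X$ has bounded density on $W$, and $e^{-\sigma/j}\in L^2(W)$ for large $j$. By dominated convergence, the densities of $e^{-F_j}\Omega_X$ converge in $L^2(W)$.

By \cite{EGZ,BBEGZ} there are bounded solutions, smooth on $X_{\rm reg}$, of
$$\omega_j^n=e^{\varphi_j-F_j}\Omega_X,\qquad \omega_j=\Lambda\theta+\ddb\varphi_j.$$
They satisfy $\Ric(\omega_j)+\omega_j=\theta'+\lambda\theta+\ddb F_j\ge0$. So they are admissible by Lemma \ref{lem:klt} and Theorem \ref{th:gss}. Apply Theorem \ref{th:conv} with $Y=X$ and $\chi=\kappa=\Lambda q^*\theta$. Since $(\Lambda\omega^s)^n=\Lambda^ne^{\Lambda\varphi-F}\Omega_X$, the limit is $\Lambda\omega^s$. Thus $\omega^s$ satisfies \eqref{eq:class}, and its completion is a compact $\RCD(-\Lambda,2n)$ space. By \eqref{eq:rics} and Proposition \ref{prop:adm}, $\omega^s$ is admissible.
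\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Take an interval with $s_{i+1}<s_i$. Let $s$ be a finite point of its closure at which $f^s$ is defined, and let $s'\ne s$ be an interior point. At the parameter $(1-\eps)s+\eps s'$ we may use the data
$$(1-\eps)\chi_s+\eps\chi_{s'}\qquad\text{and}\qquad \Omega_s^{1-\eps}\,\Omega_{s'}^{\eps},$$
because \eqref{eq:Omega} is affine on the interval. The densities of these measures are uniformly bounded, and as $\eps\to0$ they converge almost everywhere to that of $\Omega_s$. The corresponding metrics on $X$ are admissible by Lemma \ref{lem:interior}. So Theorem \ref{th:conv} applies to $W\to X\to Y^s$, with $\chi=\chi_s$ and $\kappa=\chi_{s'}$.

It shows that $\omega^s$ exists and is admissible, and that the distances converge uniformly on $W\times W$ as the parameter tends to $s$ from the side of $s'$. At a common endpoint of two intervals, the two limits solve the same equation \eqref{eq:limit} on the same space. Hence they coincide.

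Now put $Y_t=Y^{1/t}$, $f_t=f^{1/t}$ and $\omega_t=t\,\omega^{1/t}$. We have just proved (2) and (3). Part (1) follows from Theorem \ref{th:mmp} and \eqref{eq:rics}. Part (4) is the case $s=0$, where \eqref{eq:limit} is the equation defining the generalized K\"ahler-Einstein metric in \cite{ST}.
\end{proof}

Part (4) gives the Gromov-Hausdorff assertions of \cite[Conjectures 4.6 and 4.7]{LT} on the possibly singular minimal models reached by the program, provided that their canonical class is semi-ample.

We have not continued the equation on the lower-dimensional space $Y_\tau$. Also, when $T<\tau<\infty$, we have proved convergence at $\tau$ only for currents and distances. The estimates of Section 4 do not apply there, because the general fibre or the transform of $\omega_0$ may be singular. Finally, our arguments give no rate of convergence. We propose:

\begin{conj}
In Theorem \ref{th:1}, there are $C,a>0$ such that $|d_t-f^*d_T|\le C(T-t)^a$ on $M\times M$.
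\end{conj}

By Proposition \ref{prop:example}, one cannot always take $a=1/2$.

\end{document}
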